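\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qlb}{\bar{\mathbb{Q}}_\ell}
\newcommand{\on}{\operatorname}
\newcommand{\Sp}{\on{Sp}}
\newcommand{\GL}{\on{GL}}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Aut}{\on{Aut}}
\newcommand{\tr}{\on{tr}}
\newcommand{\ord}{\on{ord}}
\newcommand{\Fr}{\on{Fr}}
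\renewcommand{\H}{\on{H}}
\newtheorem{Lm}{Lemma}
\newtheorem{Th}{Theorem}
\newtheorem{Pp}{Proposition}
\newtheorem{Cor}{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\begin{document}
\title{Fundamental Fourier coefficients on $\Sp_4$\\ and its inner forms over $\Fq(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The conjecture of Resnikoff and Salda\~na predicts that a fundamental Fourier coefficient of discriminant $D$ of a Siegel cusp form of degree two is smaller than the trivial bound by a factor $|D|^{3/4-\epsilon}$. The known arguments based on the Riemann hypothesis stop at the exponent $1/2$. We pass this barrier over $\Fq(t)$, for $q$ odd and large, for all cusp forms of arbitrary level.

For the non-split inner forms of $\Sp_4$ we obtain the conjectured exponent $3/4$ when the characteristic $p$ exceeds $\deg D$, and the exponent $23/32-1/(2p)$ in general. For the split group we obtain $11/20$.
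\end{abstract}

\medskip
\centerline{\scshape 1. Introduction}

\medskip\noindent
1.1 Let $f=\sum a(T)e^{2\pi i\tr TZ}$ be a Siegel cusp form of degree two and weight $k$. The coefficients for which the discriminant $D$ of $T$ is fundamental cannot be reduced to simpler ones by Hecke operators. Consider estimates for them of the form
$$
a(T)\ll_{f,\epsilon}|D|^{k/2-\eta+\epsilon}.
$$
The trivial bound is $\eta=0$. The conjecture of Resnikoff and Salda\~na asserts that one may take $\eta=3/4$ (\cite{RS}, Conjecture~IV; we use the formulation of \cite{JLS}, Sect.~1.1).

In level one Kitaoka \cite{Ki} proved $\eta=1/4$, Kohnen \cite{Ko} proved $\eta=13/36$, and Wang and Yi \cite{WY} recently proved $\eta=5/12$. The Fourier transform of $a(T)$ over the class group is a Bessel period, whose absolute value is governed by a central $L$-value. In this way the generalized Riemann hypothesis yields $\eta=1/2$, with a further logarithmic saving (\cite{JLS}, \cite{CMS}). To go further one needs cancellation among the Bessel periods, and the $L$-values say nothing about their arguments. Whether the Riemann hypothesis implies some $\eta>1/2$ is asked in (\cite{WY}, Sect.~1). We study the problem over a rational function field.

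\medskip\noindent
1.2 Let $q$ be a power of an odd prime $p$. Set $X=\PP^1_{\Fq}$ and $F=\Fq(t)$. Write $\Ad$ for the adeles of $F$ and $\Omega$ for the canonical bundle of $X$. Let $B$ be a quaternion algebra over $F$, with standard involution $x\mapsto\bar x$ and subspace $B^0$ of elements of trace zero. Fix a sheaf $\cB$ of maximal orders in $B$. In the split case take $\cB=\on{Mat}_2(\cO_X)$.

Let $G$ be the unitary group of the hermitian form $\bar x_1y_2+\bar x_2y_1$ on the right module $B^2$. It is $\Sp_4$ if $B$ is split, and a non-split inner form of $\Sp_4$ otherwise. For $x\in B^0$ and $h\in B^*$ it contains
$$
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
m(h)=\begin{pmatrix}h&0\\0&\bar h^{-1}\end{pmatrix}.
$$

Let $\gn$ be an effective divisor containing the places where $B$ ramifies. A function $\varphi$ on $G(F)\backslash G(\Ad)$ has {\it level} $\gn$ if it is right invariant under the group $K(\gn)$ of those $g\in G(\Ad)\cap\GL_2(\hat\cB)$ that are congruent to $1$ modulo $\gn$. For $g\in G(\Ad)$ the lattice $g\hat\cB^2$ defines a vector bundle $\oplus_{i=1}^8\cO(a_i)$ on $X$. Call $\max|a_i|$ the {\it height} of $g$. Say that $\varphi$ has height $\le R$ if it vanishes at all $g$ of height $>R$. Every cusp form has finite height, because it has compact support (\cite{MW}, I.2.9).

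Fix a nontrivial additive character $\psi$ of $\Fq$. For $T\in B^0\otimes\Omega_F$ and $h\in B^*_{\Ad}$ set
$$
a_\varphi(T,h)=\int_{B^0\backslash B^0_{\Ad}}\varphi(n(x)m(h))\,\psi(\langle T,x\rangle)\,dx.
$$
Here $dx$ has total mass one, and $\langle T,x\rangle\in\Fq$ is the sum of the residues of the reduced trace of $Tx$. Assume $T$ has nonzero reduced norm. The {\it discriminant} $D$ of $(T,h)$ is the divisor of the reduced norm of $\bar hTh$, viewed as an adelic section of $\Omega^{2}$. Set $d=\deg D$ and $|D|=q^d$. Call $(T,h)$ {\it fundamental} if every multiplicity of $D-\gn$ is at most one.

The trivial bound is now $|a_\varphi(T,h)|\le\|\varphi\|_\infty$. The integral is an average of about $|D|^{3/2}$ terms, so the conjectured bound $|D|^{-3/4+\epsilon}$ expresses square root cancellation.

\begin{Th}
\label{Th_1}
There are an absolute constant $A\ge1$ and, for each $R$, a constant $c(R)$ with the following property. Let $\varphi$ have level $\gn$ and height $\le R$, where $\deg\gn\le R$. Then for every fundamental pair $(T,h)$
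\begin{equation}
\label{eq_main}
|a_\varphi(T,h)|\le A^d\,q^{\,c(R)-\eta d}\,\|\varphi\|_\infty,
\end{equation}
where one may take

\smallskip\noindent
1) $\eta=3/4$, if $B$ is a division algebra and $p>d$;

\smallskip\noindent
2) $\eta=23/32-1/(2p)$, if $B$ is a division algebra;

\smallskip\noindent
3) $\eta=11/20$, if $B$ is split.
\end{Th}

The constants do not depend on $q$. So, for $q\ge A^{1/\epsilon}$, part 1) gives the Resnikoff--Salda\~na bound
$$
|a_\varphi(T,h)|\le|D|^{-3/4+2\epsilon}\|\varphi\|_\infty
$$
for all fundamental pairs with $c(R)/\epsilon\le d<p$. Since $23/32-1/6>11/20$, parts 2) and 3) give the following statement over a fixed field.

\begin{Cor}
Let $\epsilon>0$, and let $q\ge A^{1/\epsilon}$ be odd. For every $B$ and every cusp form $\varphi$ on $G$ one has $a_\varphi(T,h)\ll_\varphi|D|^{-11/20+\epsilon}$ for all fundamental $(T,h)$. In particular, the exponent $1/2$ is exceeded as soon as $q>A^{20}$.
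\end{Cor}

This falls short of the full conjecture. We do not reach $3/4$ for the split group, nor for the non-split groups when $p$ is fixed and $d\to\infty$. Remark~\ref{Rem_limits} locates the two obstacles.

\medskip\noindent
1.3 We view $a_\varphi(T,h)$ as a value of a Fourier transform on the stack of parabolic bundles, as in (\cite{Ly}, Sect.~1.3 and 7.6.1). At a generic $T$ the required vanishing of cohomology follows from the exactness of the Fourier transform. The difference between a generic $T$ and the given one is measured by vanishing cycles. This strategy goes back to Katz's appendix to \cite{Ho}. Sawin \cite{S1} combined it with Katz's bounds for Betti numbers to get estimates over a fixed large field, and we do the same.

The closest earlier results over function fields that we know concern the mixing conjecture (\cite{ST}, \cite{S2}). The sums studied there are of the kind that occur as Fourier coefficients of Yoshida lifts. Nilpotent Higgs fields were used to bound automorphic forms on $\GL_2$ in \cite{S3}.

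In our situation the vanishing cycles are supported on a variety of Higgs fields, whose dimension can be proportional to $d$. We show that its large components are governed by lines $v$ on which the binary form $T$ takes a nearly square value. If $B$ is a division algebra, none of these lines is defined over $F$. When the lines are rigid, the cohomology in high degrees is therefore a direct sum of pieces that Frobenius permutes without fixed points. It then has trace zero, and we do not need to show that it vanishes. Lines can fail to be rigid only when $p\le d$, and in that case we control them by intersection theory on a product of curves.

Sect.~2--3 contain the reduction to Higgs fields, and Sect.~4--5 their geometry. The theorem is proved in Sect.~6--7.

\bigskip
\centerline{\scshape 2. Fourier coefficients as exponential sums}

\medskip\noindent
2.1 {\scshape Notation\ } From now on $k$ is an algebraic closure of $\Fq$. Fix $\ell\ne p$ and an isomorphism $\Qlb\cong\mathbb{C}$. Write $\cL_\psi$ for the Artin--Schreier sheaf, and $\cL_\chi$ for the Kummer sheaf of a character $\chi$ of $\Fq^*$. We identify quadratic forms with symmetric bilinear forms and write $T[v]=T(v,v)$.

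The symbol $O(1)$ denotes a quantity bounded in terms of $R$ alone. We fix a fundamental pair with $a_\varphi(T,h)\ne0$. This forces $d\ge-O(1)$ (see Sect.~2.3), and for $d=O(1)$ the theorem follows from the trivial bound. So we assume that $d$ is large in terms of $R$.

\medskip\noindent
2.2 {\scshape Stacks\ } Let $\cG$ be the unitary group scheme of $\cB^2$ over $X$. It is smooth because $p$ is odd. Let $\cP\subset\cG$ be the upper triangular subgroup and $\cM=\cB^*$ the diagonal one. For a smooth closed subgroup $\cH\subset\cG$, let $\Bun_{\cH}$ be the stack of $\cH$-torsors on $X$ {\it trivialized along} $\gn$. It is smooth, and its tangent space at $\cF$ is $\H^1(X,\mathfrak{h}_{\cF}(-\gn))$, where $\mathfrak h$ is the Lie algebra of $\cH$. Hence, for $\cH\subset\cH'$, the map $\Bun_{\cH}\to\Bun_{\cH'}$ is smooth wherever
\begin{equation}
\label{eq_smooth}
\H^1(X,(\mathfrak{h}'/\mathfrak{h})_{\cF}(-\gn))=0.
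\end{equation}

A point of $\Bun_{\cG}$ is a rank 8 vector bundle $\cE$ with a right $\cB$-action, a unimodular hermitian form and a level structure. The set $G(F)\backslash G(\Ad)/K(\gn)$ embeds in the set of isomorphism classes in $\Bun_{\cG}(\Fq)$.

By Tsen's theorem $B$ splits over $k(t)$, and at the ramified points $\cB_k$ is an Iwahori order. So there is a rank 2 bundle $L_0$ on $X_k$, of degree $0$ or $1$, with
$$
{\cal E}nd(L_0)(-\gn)\subset\cB_k\subset{\cal E}nd(L_0).
$$
Take $L_0=\cO^2$ in the split case. In the non-split case $\H^0(X,\cB)$ is a finite subfield of $B$, so it has dimension $\le 2$. In both cases the line bundle summands of $L_0$ and of $\cB$ have degree $O(1)$. A point $y$ of height $\le R$ is thus described by $O(1)$ coefficients. It follows that there are $q^{O(1)}$ double cosets of height $\le R$, and that $\dim\Aut(y)=O(1)$ for each of them.

Set $\cA=\det L_0$ and $\cN=\cA\otimes\Omega(2\gn)$. Through the homomorphism $\cG_k\to\Sp(L_0\oplus L_0)$, a point $\cF\in\Bun_{\cG}(k)$ gives a rank 4 bundle $M$ with a symplectic form $\omega:\wedge^2M\to\cA$, and
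$$
\mathfrak{sp}(M)(-\gn)\subset\mathfrak{g}_{\cF}\subset\mathfrak{sp}(M).
$$
By Serre duality and the trace form, a cotangent vector $\theta$ at $\cF$ is a section of $\mathfrak{sp}(M)\otimes\Omega(2\gn)$, that is, a Higgs field. Using $\omega$ we also view $\theta$ as an $\cN$-valued quadratic form on $M$.

Conjugation by $\on{diag}(\lambda,1)$ defines an action of $\Gm$ on $\cG$, hence on $\Bun_{\cG}$ and $\Bun_{\cP}$. It is trivial on $\cM$ and multiplies the unipotent radical of $\cP$ by $\lambda$.

\medskip\noindent
2.3 {\scshape The binary form\ } The element $h$ defines an $\Fq$-point of $\Bun_{\cM}$, and hence a rank 2 bundle $L=hL_0$ on $X_k$. Let $\cV$ be the rank 3 bundle on $X$ given by the lattice $h\hat\cB^0(-\gn)\bar h$. Then
$$
\Sym^2L\otimes\cA^{-1}(-2\gn)\subset\cV_k\subset\Sym^2L\otimes\cA^{-1}(-\gn).
$$
Set $V=\H^1(X,\cV)$. The function $\varphi(n(x)m(h))$ depends only on the image of $x$ in $V(\Fq)$. As $a_\varphi(T,h)\ne0$, we get $T\in V^*=\H^0(X,\cV^*\otimes\Omega)$. In particular, $T$ is an $\cN$-valued quadratic form on $L$. Its determinant $\Delta$ is a section of $(\cN\otimes\det L^{-1})^{2}$ with divisor $D+4\gn$. Put
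$$
\gamma=\deg\cN-\deg L=d/2+O(1).
$$
The zeros of $\Delta$ outside $\gn$ are simple, and its zeros on $\gn$ have total multiplicity $O(1)$.

Since $d$ is large, $\Delta$ has a simple zero. So $T$ is anisotropic over $k(t)$, and every line subbundle of $L$ has degree $\le\frac12\deg\cN$. After replacing $\gn$ by $2\gn$, we may therefore assume $\H^0(X,\cV)=0$. By Riemann--Roch
$$
N:=\dim V=3d/2+O(1).
$$
Write $L=L_1\oplus L_2$ with $\deg L_1\ge\deg L_2$, and put $\nu_0=\deg\cN-2\deg L_1\ge0$. This is the least degree of a value of $T$.

Near $h$ the map $\Bun_{\cP}\to\Bun_{\cM}$ is a vector bundle, with fibre $V$ over $h$. Write $\cF_x\in\Bun_{\cG}$ for the image of $x\in V$. The corresponding symplectic bundle is an extension
$$
0\to L\to M_x\to L^*\otimes\cA\to0.
$$
The pull-back to $V$ of a cotangent vector $\theta$ at $\cF_x$ is the quadratic form $\theta|_L$, once the trace form is suitably normalized.

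\medskip\noindent
2.4 {\scshape The sums\ } Let $y\in\Bun_{\cG}(\Fq)$ be a double coset of height $\le R$. Let $Z$ be the scheme of pairs consisting of $x\in V$ and an isomorphism $y\cong\cF_x$. For a character $\chi$ of $\Fq^*$, let $K_{y,\chi}$ be the direct image with compact support of $\cL_\chi$ under the map $\Gm\to\Bun_{\cG}$, $\lambda\mapsto\lambda y$. This map has fibres of dimension $O(1)$. So $K_{y,\chi}$ lies in ordinary degrees $\le O(1)$, and it is $(\Gm,\cL_\chi)$-equivariant. Set
$$
H^i_{y,\chi}=\H^i_c(V_k,\;K_{y,\chi}|_V\otimes T^*\cL_\psi)
=\H^i_c\big((\Gm\times Z)_k,\;\cL_\chi(\lambda)\otimes\cL_\psi(\lambda\langle T,x\rangle)\big).
$$
The equality holds by base change.

\begin{Lm}
\label{Lm_Betti}
One has $\sum_i\dim H^i_{y,\chi}\le A^d$ for an absolute constant $A$.
\end{Lm}
\begin{proof}
The rank 8 bundle $\cE_x$ of $\cF_x$ is an extension of $\bar h^{-1}\cB$ by $h\cB$. The line bundle summands of these two bundles and of $\cV$ have degrees of absolute value $\le d+O(1)$. Use such splittings to trivialize them on the two standard charts of $\PP^1$. Represent $x$ by a \v Cech cocycle that depends linearly on $x$, using the monomial basis of $V$. Its entries are Laurent polynomials whose degrees are bounded by an absolute multiple of $d$.

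A map $\cE_y\to\cE_x$ is then a pair of $8\times8$ polynomial matrices satisfying a gluing equation. That equation bounds their degrees by an absolute multiple of $d$. We take their coefficients and the coordinates of $x$ as variables. The gluing equation and the compatibility with the hermitian forms have degree $\le2$ in these variables. The compatibilities with $\cB$ and with the level structures have degree $1$. A map preserving the unimodular forms is automatically invertible.

Thus $\Gm\times Z$ is an affine scheme given by at most $n$ equations of degree $\le2$ in at most $n$ variables, where $n$ is an absolute multiple of $d$. By (\cite{Ka}, Theorem~12), on such a scheme the sum of the compactly supported Betti numbers of $\cL_\chi(f_1)\otimes\cL_\psi(f_2)$, with $f_1$ invertible and $\deg f_1,\deg f_2\le2$, is at most $A_1^{n}$ for an absolute constant $A_1$.
\end{proof}

\begin{Pp}
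\label{Pp_reduction}
Let $\delta\ge0$. Assume that $\tr(\Fr,H^i_{y,\chi})=0$ for all $y,\chi$ and all $i>N+\delta+O(1)$. Then (\ref{eq_main}) holds with $\eta d=3d/4-\delta/2$.
\end{Pp}
\begin{proof}
We have
$$
a_\varphi(T,h)=q^{-N}\sum_y\frac{\varphi(y)}{|\Aut(y)(\Fq)|}\sum_{Z(\Fq)}\psi(\langle T,x\rangle),
$$
where $y$ takes $q^{O(1)}$ values. By the trace formula, the inner sum is the average over $\chi$ of $\sum_i(-1)^i\tr(\Fr,H^i_{y,\chi})$. The eigenvalues of Frobenius on $H^i_{y,\chi}$ have absolute value $\le q^{i/2}$ (\cite{De}, 3.3.1). By Lemma~\ref{Lm_Betti}, the inner sum is at most $A^dq^{(N+\delta)/2+O(1)}$ in absolute value.
\end{proof}

\bigskip
\centerline{\scshape 3. Vanishing cycles}

\medskip\noindent
3.1 The map $V\to\Bun_{\cG}$ need not be smooth, so we will let $h$ vary as well. Consider the following data over $\Fq$:
\begin{itemize}
\item a scheme $E$ with an \'etale map $u:E\to\A^e$, such that $u^{-1}(0)$ is a single rational point $o$;
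\item a smooth algebraic stack $\cY$ with a $\Gm$-action, and a smooth equivariant map $f:E\times V\to\cY$, where $\Gm$ acts by homotheties on $V$;
\item a $(\Gm,\cL_\chi)$-equivariant constructible complex $K_{\cY}$ on $\cY$, lying in ordinary degrees $\le b$.
\end{itemize}
Set $K=f^*K_{\cY}$, $K_o=K|_{o\times V}$ and $W=V\times\A^e$. Let $\hat\Sigma\subset W$ be the closed set of those $(x,\zeta)$ for which the covector $\zeta\cdot du+T$ at $(o,x)$ is the pull-back of a covector on $\cY$. If this holds, then by equivariance it holds for the covector $\zeta\cdot du+\lambda^{-1}T$ at $(o,\lambda x)$. So $\hat\Sigma$ is a cone. Let $\Sigma\subset\PP(W)_k$ be its projectivization.

\begin{Pp}
\label{Pp_vanishing}
Let $\Sigma^0\subset\Sigma$ be a closed Frobenius stable subset of dimension $\le\delta$, where $\delta\ge0$. Assume that no connected component of $\Sigma-\Sigma^0$ is stable under Frobenius. Then
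$$
\tr\big(\Fr,\H^i_c(V_k,K_o\otimes T^*\cL_\psi)\big)=0\qquad\mbox{for }\; i>N+b+\delta+3.
$$
In particular, this holds with $\delta=\max(0,\dim\Sigma)$.
\end{Pp}
\begin{proof}
{\bf Step 1}. Let $\hat K$ be the unshifted Fourier transform of $K_o$. Its stalk at $T'\in V^*$ is $R\Gamma_c(V_k,K_o\otimes T'^*\cL_\psi)$. The complex $K_o$ lies in perverse degrees $\le N+b$, and $K_o\mapsto\hat K[N]$ is perverse t-exact (\cite{La}, 1.3.2.3). So $\hat K$ lies in ordinary degrees $\le N+b$ over a dense open subset of $V^*$.

Choose a polynomial map $s\mapsto T_s$ from $\A^1$ to $V^*$, defined over $\Fq$, which meets this open subset and has $T_0=T$. One may take $T_s=T+(s,s^a,s^{a^2},\ldots)$ with $a$ large. Let $S$ be the henselization of $\A^1$ at $0$, and let $\Phi$ denote vanishing cycles over $S$. We make Frobenius act on vanishing cycles through a chosen lift to the Galois group of the generic point. The specialization triangle gives equivariant isomorphisms
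\begin{equation}
\label{eq_spec}
\H^{i-1}(\Phi(\hat K|_S))\cong\H^i(\hat K_T)\qquad\mbox{for }\; i>N+b+1.
\end{equation}

\noindent
{\bf Step 2}. On $E\times W\times S$ consider the function $w=\langle T_s,x\rangle+\zeta\cdot u$ and the complex $K\otimes w^*\cL_\psi$. Integration over $\zeta$ imposes $u=0$. So the direct image with compact support of this complex on $E\times S$ is $\hat K|_S[-2e](-e)$, placed on $o\times S$.

Let $J$ be the direct image with compact support of its restriction under
$$
E\times(W-0)\times S\to E\times\PP(W)\times S.
$$
The restriction of $K\otimes w^*\cL_\psi$ to $E\times0\times S$ is constant along $S$, so it has no vanishing cycles. As $\PP(W)$ is proper, we get
\begin{equation}
\label{eq_proper}
R\Gamma\big((o\times\PP(W))_k,\Phi(J)\big)\cong\Phi(\hat K|_S)[-2e](-e).
\end{equation}

\noindent
{\bf Step 3}. We claim that $\Phi(J)$ is supported on $o\times\Sigma$. Let $I$ be the complex on $\A^1$ obtained by integrating $\cL_\chi(\lambda)\otimes\cL_\psi(\lambda a)$ over $\lambda\in\Gm$. By the equivariance of $K$, the pull-back of $J$ to $E\times(W-0)\times S$ is $K\otimes w^*I$. This is the pull-back of $K_{\cY}\boxtimes I\boxtimes\Qlb$ under
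$$
(f,w,s):E\times(W-0)\times S\to\cY\times\A^1\times S.
$$
So it has no vanishing cycles where this map is smooth. At a point of the special fibre, the map is smooth unless $dw=T+\zeta\cdot du+u\cdot d\zeta$ comes from $\cY$. That requires $u=0$ and $(x,\zeta)\in\hat\Sigma$. The claim follows.

\smallskip\noindent
{\bf Step 4}. The complex $J$ lies in ordinary degrees $\le b+2$, and $\dim E\times\PP(W)=N+2e-1$. Nearby cycles are right t-exact (\cite{BBD}, 4.4.2). Hence $\Phi(J)$ lies in perverse degrees $\le N+2e+b+1$, and
$$
\H^j(\Sigma^0,\Phi(J))=0\qquad\mbox{for }\; j>N+2e+b+1+\delta.
$$
Together with (\ref{eq_spec}) and (\ref{eq_proper}), this gives
$$
\H^i(\hat K_T)\cong\H^{i+2e-1}_c(\Sigma-\Sigma^0,\Phi(J))(e)\qquad\mbox{for }\; i>N+b+\delta+3.
$$
The right hand side is a direct sum over the connected components of $\Sigma-\Sigma^0$. Frobenius permutes these components and fixes none of them. So its trace is zero.
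\end{proof}

\bigskip
\centerline{\scshape 4. Higgs fields}

\medskip\noindent
4.1 We first record a property of extensions of the form $T$. Let $Q$ be a bundle of rank $1$ or $2$ on $X_k$. Consider an extension $0\to L\to M\to Q\to0$ and an $\cN$-valued quadratic form $\theta$ on $M$ with $\theta|_L=T$. The $\theta$-orthogonal complement $L^\perp$ of $L$ gives a splitting of the extension at the generic point. Let $\wp$ be the collection of the polar parts of this splitting. It represents the class of the extension in $\H^1(X,Q^*\otimes L)$.

Identify $L^\perp$ with $Q$ at the generic point, and set $\xi=\Delta\cdot\theta|_{L^\perp}$. In terms of a local regular splitting, write
$$
\theta=\begin{pmatrix}T&Y\\{}^tY&Y'\end{pmatrix}.
$$
Then $L^\perp$ is the graph of $-T^{-1}Y$, and $\xi=\Delta Y'-{}^tY(\Delta T^{-1})Y$. So $\xi$ is regular:
$$
\xi\in\H^0(X,\Sym^2Q^*\otimes(\det L)^{-2}\otimes\cN^3).
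$$

\begin{Lm}
\label{Lm_polar}
For a given $\xi$, the possible $\wp$ lie in a variety of dimension $O(1)$.
\end{Lm}
\begin{proof}
The poles of $T^{-1}Y$ are bounded by the divisor of $\Delta$. The points of $\gn$ therefore contribute $O(1)$ parameters. At any other zero $P$ of $\Delta$ we may take $T=\on{diag}(1,\varpi)$, with $\varpi$ a local parameter. Let $Y_2$ be the second row of $Y$. The polar part at $P$ is determined by $Y_2(P)$. Since $\xi(P)=-{}^tY_2(P)Y_2(P)$, the row $Y_2(P)$ is determined by $\xi$ up to sign.
\end{proof}

\noindent
4.2 In Sect.~4.2--5 assume $\nu_0\ge4\deg\gn$. Choose a smooth map $E\to\Bun_{\cM}$ from a scheme with a rational point $o$ lying over $h$ (\cite{LM}, 6.3). After shrinking $E$, we have a map $u$ as in Sect.~3.1 and a trivialization $E\times_{\Bun_{\cM}}\Bun_{\cP}\cong E\times V$.

The twist of $(\mathfrak{g}/\mathfrak{p})(-\gn)$ by $h$ contains $\Sym^2L^*\otimes\cA(-2\gn)$ with torsion quotient. So (\ref{eq_smooth}) holds by the assumption on $\nu_0$. After shrinking $E$ again, $f:E\times V\to\Bun_{\cG}$ is smooth. We are in the situation of Sect.~3.1, with $\cY=\Bun_{\cG}$ and $K_{\cY}=K_{y,\chi}$.

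Pull-back of covectors under a smooth map is a closed embedding. Hence
$$
\hat\Sigma\cong\{(x,\theta)\mid x\in V,\;\theta\in T^*_{\cF_x}\Bun_{\cG},\;\theta|_L=T\}.
$$
Sect.~4.1, applied with $Q=L^*\otimes\cA$, defines a morphism $\xi$ on $\hat\Sigma$.

\begin{Lm}
\label{Lm_fibres}
The fibres of $\xi$ on $\hat\Sigma$ have dimension $O(1)$.
\end{Lm}
\begin{proof}
By Lemma~\ref{Lm_polar} we may fix $\wp$ as well as $\xi$. The kernel of $V\to\H^1(X,Q^*\otimes L)$ has dimension $O(1)$, so we may also fix $x$. The splitting $L^\perp$ is then determined up to a section of $Q^*\otimes L=L\otimes L\otimes\cA^{-1}$. These sections form a space of dimension $O(1)$, because $\deg L_1\le O(1)$. Finally, $\theta$ is determined by $T$, $L^\perp$ and $\xi$.
\end{proof}

\noindent
4.3 {\scshape The nilpotent locus\ } The nontrivial coefficients of the characteristic polynomial of $\theta$ are sections of $\Omega(2\gn)^{2}$ and $\Omega(2\gn)^{4}$. A homothety $\lambda$ of $\hat\Sigma$ transports $\theta$ by an automorphism of $\cG$ and multiplies it by $\lambda$. So these coefficients are homogeneous of degrees $2$ and $4$. The locus $\Sigma^{nil}\subset\Sigma$ where $\theta$ is nilpotent is therefore cut out by $\beta=O(1)$ hypersurfaces. In particular,
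\begin{equation}
\label{eq_nil}
\dim\Sigma\le\dim\Sigma^{nil}+\beta,
\end{equation}
where the empty set has dimension $-1$.

A line $v$ in the generic fibre of $L$ is the same as a line subbundle of $L$. The restriction $T[v]$ is a nonzero section of $v^{-2}\otimes\cN$. Write its divisor as $\sum_{i=1}^rn_iP_i$ with distinct $P_i\in X(k)$, and set
$$
\nu(v)=\sum n_i,\qquad\rho(v)=\sum\lceil n_i/2\rceil,\qquad r_p(v)=\#\{i\mid p\mbox{ divides }n_i\}.
$$

\begin{Lm}
\label{Lm_nilpotent}
Let $(x,\theta)\in\hat\Sigma$ with $\theta$ nilpotent and $\xi\ne0$. Viewed as a twisted section of $\Sym^2L$, the tensor $\xi$ is a multiple of $v\otimes v$ for a unique line $v$. At the generic point $\ker\theta$ is a line, and $v$ is the intersection of $L$ with the $\omega$-orthogonal complement of $\ker\theta$.

One has $\rho(v)\le\gamma+O(1)$. The nilpotent points with a given $v$ form a set of dimension $\le\gamma-\rho(v)+O(1)$.
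\end{Lm}
\begin{proof}
Set $z=\Delta\cdot\omega|_{L^\perp}$. This is a rational section of $(\det L)^{-1}\otimes\cN^2\otimes\cA^{-1}$, a line bundle of degree $\gamma+O(1)$. In dual bases of $L$ and $L^\perp$ we have
$$
\theta=\begin{pmatrix}T&0\\0&\xi/\Delta\end{pmatrix},\qquad
\omega=\begin{pmatrix}0&1\\-1&(z/\Delta)j\end{pmatrix},\qquad
j=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
$$
Hence
$$
\det(\theta-\lambda\omega)=\Delta\det\Big(\frac{\xi}{\Delta}+\lambda^2T^{-1}-\frac{\lambda z}{\Delta}j\Big)
=\lambda^4+\frac{\tr(T\xi)+z^2}{\Delta}\lambda^2+\frac{\det\xi}{\Delta}.
$$
If $\theta$ is nilpotent, then $\det\xi=0$. So $\xi=\mu\,v\otimes v$, where $v$ is a line subbundle and $\mu$ is a nonzero regular section of the appropriate line bundle. The kernel of $\theta$ is the annihilator of $v$ in $L^\perp$, which gives the description of $v$.

We also get $z^2=-\mu T[v]$. So $z$ is regular, nonzero, and vanishes on $\sum\lceil n_i/2\rceil P_i$. This bounds $\rho(v)$, and confines $z$ to a space of dimension $\le\gamma-\rho(v)+O(1)$. The pair $(v,z)$ determines $\xi$. Now apply Lemma~\ref{Lm_fibres}.
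\end{proof}

\bigskip
\centerline{\scshape 5. Families of lines}

\medskip\noindent
5.1 Fix positive integers $n_1,\ldots,n_r$, and define $\nu,\rho,r_p$ from them as above. Let $\cL$ be a line bundle with $\deg\cN-2\deg\cL=\nu$. Let $U$ be the scheme classifying a nowhere vanishing map $v:\cL\to L$ and distinct points $P_1,\ldots,P_r$ of $X_k$ such that $T[v]$ has divisor $\sum n_iP_i$. Let $\kappa$ be the dimension of the family of line subbundles of $L$ that come from $U$. Since $v$ can be rescaled, $\kappa\le\dim U-1$.

\begin{Lm}
\label{Lm_tangent}
One has $\kappa\le r_p+\max(0,\rho-\gamma+O(1))$.
\end{Lm}
\begin{proof}
Let $(\dot v,\dot P_i)$ be a tangent vector to $U$. The variation $2T(v,\dot v)$ of $T[v]$ vanishes to order $\ge n_i-1$ at $P_i$. Put $\tau=v\wedge\dot v$. This is a section of $\cL^{-2}\otimes\det L$, which has degree $\nu-\gamma$.

Near $P_i$ complete $v$ to a basis $v,v'$ of $L$, and use this basis to trivialize $\det L$. Then
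$$
T(v,\dot v)\equiv\tau\,T(v,v'),\qquad T(v,v')^2\equiv-\Delta\pmod{T[v]}.
$$
If $n_i>\ord_{P_i}\Delta$, the second congruence gives $2\ord_{P_i}T(v,v')=\ord_{P_i}\Delta$. For $P_i\notin\gn$ and $n_i\ge2$ this forces $T(v,v')$ to be a unit, since $\ord_{P_i}\Delta\le1$. So $\ord_{P_i}\tau\ge n_i-1$ for all $P_i\notin\gn$. For $P_i\in\gn$ we get $\ord_{P_i}\tau\ge n_i-1-\ord_{P_i}\Delta$.

Thus $\tau$ vanishes on a fixed divisor of degree $\ge\nu-r-O(1)$. It lies in a space of dimension $\le\max(0,r-\gamma+O(1))$, and $r\le\rho$. If $\tau=0$, then $\dot v$ is a constant multiple of $v$, and therefore $n_i\dot P_i=0$ for all $i$. Such tangent vectors form a space of dimension $\le1+r_p$.
\end{proof}

\noindent
5.2 Lemma~\ref{Lm_tangent} allows lines to move when some multiplicity is divisible by $p$. The next lemma limits this. Its proof is of the same type as that of the Castelnuovo--Severi inequality.

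\begin{Lm}
\label{Lm_moving}
If $\kappa>0$, then $\rho\ge\frac78\gamma-O(1)$.
\end{Lm}
\begin{proof}
{\bf Step 1}. Let $\pi:C\to X_k$ be the smooth double cover obtained by adjoining $\sqrt{-\Delta}$. Let $\sigma$ be its involution and $g$ its genus. Then $\gamma':=g+1=\gamma+O(1)$. Over $k(C)$ the form $T$ is proportional to a product $l_+l_-$ of two linear forms exchanged by $\sigma$.

Choose a smooth projective connected curve $S$ and a $k(S)$-point $(v,P_i)$ of $U$ whose line is not constant. After replacing $S$ by a cover, every $P_i:S\to X_k$ lifts to $C$. Consider the rational function $\Lambda=l_+(v)/l_-(v)$ on $C\times S$.

Let $I$ be the set of those $i$ for which $P_i$ is not constant. For $i\in I$, the cover $\pi$ is \'etale over the point $P_i$ of $X_{k(S)}$, and $l_+,l_-$ form a basis of $\pi^*L^*$ at both points above it. As $v$ does not vanish, $l_+(v)$ vanishes to order $n_i$ at one of these points and is a unit at the other. Let $\Gamma_i\subset C\times S$ be the graph of the first point, and let $d_i>0$ be the degree of the corresponding map $S\to C$. Set $\Gamma_i^-=\Gamma_i-\sigma\Gamma_i$. Then
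$$
\on{div}\Lambda=\sum_{i\in I}n_i\Gamma_i^-+\mbox{(fibres of the two projections)}.
$$
If $I$ were empty, $\Lambda$ would be a product of a function on $C$ and a function on $S$. Since $\sigma^*\Lambda=\Lambda^{-1}$, the second factor would be constant, and so would the line. Hence $I\ne\emptyset$.

\smallskip\noindent
{\bf Step 2}. The class $\Gamma_i^-$ is orthogonal to the fibres of both projections. The map $P_i$ has degree $2d_i$. The projection formula for $C\times S\to\PP^1\times S$ gives
$$
\Gamma_i\cdot(\Gamma_j+\sigma\Gamma_j)=2d_i+2d_j.
$$
As $\Gamma_i^2=(2-2g)d_i$, we get $(\Gamma_i^-)^2=-8gd_i$. For $j\ne i$ we have $\Gamma_i\cdot\sigma\Gamma_j\ge0$, so $\Gamma_i^-\cdot\Gamma_j^-\le4(d_i+d_j)$. Intersecting $\on{div}\Lambda$ with $\Gamma_i^-$ yields
$$
2gn_id_i\le\sum_{j\in I,\,j\ne i}n_j(d_i+d_j).
$$
With $\nu'=\sum_{i\in I}n_i$, this reads
\begin{equation}
\label{eq_heights}
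(2\gamma'n_i-\nu')\,d_i\le\sum_{j\in I}n_jd_j\qquad(i\in I).
\end{equation}

\noindent
{\bf Step 3}. Let $r_1$ be the number of $i\in I$ with $n_i=1$, so that $\rho\ge(\nu'+r_1)/2$. If $\nu'\ge2\gamma'$, we are done. Otherwise put $a=2\gamma'-\nu'>0$. Multiply (\ref{eq_heights}) by $n_i/(2\gamma'n_i-\nu')$ and sum over $i$. We obtain
$$
1\le\sum_{i\in I}\frac{n_i}{2\gamma'n_i-\nu'}\le\frac{r_1}{a}+\frac{\nu'-r_1}{2\gamma'+a}.
$$
Clearing denominators gives $r_1\ge a^2/\gamma'$. Therefore
$$
\rho\ge\gamma'-\frac a2+\frac{a^2}{2\gamma'}\ge\frac78\gamma'.
$$
\end{proof}

\noindent
5.3 Let $\Sigma'\subset\Sigma^{nil}$ be an irreducible closed subset on which $\xi$ is not identically zero. On a dense open subset of $\Sigma'$ the line $v$ varies algebraically, and the multiplicities $n_i$ are constant. Write $\nu,\rho,r_p$ for the resulting invariants. Call $\Sigma'$ {\it rigid} if $v$ is constant on this open subset.

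\begin{Pp}
\label{Pp_dimension}
i) One has $\dim\Sigma'\le\gamma-\rho+r_p+O(1)$. If $\Sigma'$ is rigid, then $\dim\Sigma'\le\gamma-\rho+O(1)$.

\smallskip\noindent
ii) If $\Sigma'$ is not rigid, then $\dim\Sigma'\le d/16+d/p+O(1)$.

\smallskip\noindent
iii) If $\Sigma'$ is not rigid and $p>d$, then $\dim\Sigma'=O(1)$.
\end{Pp}
\begin{proof}
Part i) follows from Lemmas~\ref{Lm_nilpotent} and \ref{Lm_tangent}, since $\rho\le\gamma+O(1)$. We also have $r_p\le2\rho/p\le d/p+O(1)$. So ii) follows from i) and Lemma~\ref{Lm_moving}.

In case iii) we have $r_p=O(1)$. If $r_p>0$, then $\rho\ge p/2\ge\gamma-O(1)$. If $r_p=0$, then $\rho\ge\gamma-O(1)$ by Lemma~\ref{Lm_tangent}, because $\kappa>0$. In both cases i) gives the assertion.
\end{proof}

\bigskip
\centerline{\scshape 6. The non-split forms}

\medskip\noindent
6.1 In this section $B$ is a division algebra, and we prove parts 1) and 2) of Theorem~\ref{Th_1}. Set $\delta=0$ in case 1), and $\delta=d/16+d/p$ in case 2).

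The global endomorphisms of the right $\cB$-module $h\cB$ form a finite subring of $B$. This is a field of dimension $\le2$ over $\Fq$. After extension of scalars to $k$ it contains $\H^0(X,{\cal E}nd(L)(-\gn))$. Hence $\deg L_1-\deg L_2=O(1)$, and $\nu_0=\gamma+O(1)$. So the results of Sect.~4.2--5 apply.

The lines in the generic fibre of $L$ correspond to the two-dimensional right ideals of $B\otimes_Fk(t)$. They are the $k(t)$-points of the Severi--Brauer conic of $B$. Frobenius acts on them without fixed points, because this conic has no $F$-point. Lemma~\ref{Lm_nilpotent} describes $v$ in terms of the kernel of $\theta$, the hermitian form and the submodule $h\cB\subset\cE_x$. So the map $(x,\theta)\mapsto v$ commutes with Frobenius.

\medskip\noindent
6.2 It remains to extend $v$ from the nilpotent locus to most of $\Sigma$. We use Grothendieck's connectedness theorem (\cite{Gr}, XIII, 2.1 and 2.3) in the following form. The intersection of an irreducible projective variety of dimension $n$ with $\beta<n$ hypersurfaces is connected, and it remains connected after removing any closed subset of dimension $<n-\beta-1$.

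\begin{Pp}
\label{Pp_free}
There is a closed Frobenius stable subset $\Sigma^0\subset\Sigma$ of dimension $\le\delta+O(1)$ such that no connected component of $\Sigma-\Sigma^0$ is stable under Frobenius.
\end{Pp}
\begin{proof}
Let $\Sigma_\xi\subset\Sigma$ be the locus $\xi=0$. It has dimension $O(1)$ by Lemma~\ref{Lm_fibres}. By Proposition~\ref{Pp_dimension} we can choose $\delta'=\delta+O(1)$, with $\delta'>\max(0,\dim\Sigma_\xi)$, so that every irreducible closed subset of $\Sigma^{nil}$ of dimension $\ge\delta'$ is rigid.

For a line $v$, let $\Sigma(v)\subset\Sigma^{nil}$ be the closed subset where $\xi$ is a multiple of $v\otimes v$. For $v\ne v'$ we have $\Sigma(v)\cap\Sigma(v')\subset\Sigma_\xi$.

Call an irreducible component $\Sigma_a$ of $\Sigma$ {\it large} if $\dim\Sigma_a\ge\delta'+\beta+1$. In this case every irreducible component of $\Sigma_a\cap\Sigma^{nil}$ has dimension $\ge\delta'$, so it lies in some $\Sigma(v)$. Thus $(\Sigma_a\cap\Sigma^{nil})-\Sigma_\xi$ is covered by finitely many of the disjoint closed subsets $\Sigma(v)-\Sigma_\xi$. It is nonempty, and it is connected by Grothendieck's theorem. So there is a unique line $v_a$ with
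$$
\Sigma_a\cap\Sigma^{nil}\subset\Sigma(v_a).
$$

Suppose that $\Sigma_a$ and $\Sigma_{a'}$ are large and $v_a\ne v_{a'}$. Then $\Sigma_a\cap\Sigma_{a'}\cap\Sigma^{nil}\subset\Sigma_\xi$. Since $\Sigma^{nil}$ is cut out by $\beta$ hypersurfaces, $\dim(\Sigma_a\cap\Sigma_{a'})\le\delta'+\beta$.

Let $\Sigma^0$ be the union of these intersections and of the components that are not large. It is Frobenius stable and has dimension $\le\delta+O(1)$. On $\Sigma-\Sigma^0$, the rule that sends a point of $\Sigma_a$ to $v_a$ is well defined and locally constant, and it commutes with Frobenius. A stable connected component would give a line fixed by Frobenius. By Sect.~6.1 there is none.
\end{proof}

By Propositions~\ref{Pp_vanishing} and \ref{Pp_free}, the hypothesis of Proposition~\ref{Pp_reduction} holds with our $\delta$. We get $\eta=3/4$ in case 1), and $\eta=3/4-1/32-1/(2p)$ in case 2). This proves parts 1) and 2) of Theorem~\ref{Th_1}. \qed

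\bigskip
\centerline{\scshape 7. The split form}

\medskip\noindent
7.1 Now let $B$ be split, so that $\cG=\Sp_4$ and $\cA=\cO$. We will choose data as in Sect.~3.1 for which
\begin{equation}
\label{eq_split}
\dim\Sigma\le\tfrac45\gamma+O(1).
\end{equation}
Propositions~\ref{Pp_reduction} and \ref{Pp_vanishing} then apply with $\delta=2d/5$, and they give $\eta=3/4-1/5=11/20$. The choice of the data depends on the size of $\nu_0$.

\medskip\noindent
7.2 {\scshape Large minimum\ } Assume $\nu_0\ge2\gamma/5$, and use the data of Sect.~4.2. By (\ref{eq_nil}) and Lemma~\ref{Lm_fibres}, it suffices to bound the dimension of a subset $\Sigma'$ as in Sect.~5.3.

If $\nu<\gamma$, then $v$ has degree $>\frac12\deg L$, so $v=L_1$. Hence $\Sigma'$ is rigid and $\rho\ge\nu_0/2\ge\gamma/5$. Proposition~\ref{Pp_dimension} i) gives $\dim\Sigma'\le4\gamma/5+O(1)$.

Suppose $\nu\ge\gamma$. We have $\lceil n/2\rceil\ge n/3$ for all $n\ge1$. We also have $\lceil n/2\rceil-1\ge n/3$ for $n=3$ and for $n\ge5$, and in particular whenever $p$ divides $n$. So $\rho-r_p\ge\nu/3$, and Proposition~\ref{Pp_dimension} i) gives $\dim\Sigma'\le2\gamma/3+O(1)$. This proves (\ref{eq_split}) in the present case.

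\medskip\noindent
7.3 {\scshape Small minimum\ } Assume $\nu_0<2\gamma/5$. Then $L_1$ is the unique line subbundle of $L$ of maximal degree, so it is defined over $\Fq$. After translating $(T,h)$ by $\GL_2(F)$, we may assume that $L_1$ is generically the first coordinate line. Using the Iwasawa decomposition, and replacing $\varphi$ by a right translate under $m(\GL_2(\hat\cO))$, we may also assume that $h$ is upper triangular. These operations preserve the level, the height, the sup-norm and the discriminant.

Let $\cQ\subset\cG$ be the stabilizer of the first coordinate line in the four-dimensional representation. Choose $E$ as in Sect.~4.2, but with a smooth map to $\Bun_{\cM\cap\cQ}$ instead of $\Bun_{\cM}$. Then $E\times V\to\Bun_{\cP\cap\cQ}$ is smooth. The twist of $\mathfrak{q}/(\mathfrak{p}\cap\mathfrak{q})$ is $L_2^{-2}$, which has large degree. So, by (\ref{eq_smooth}), the map
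$$
f:E\times V\to\cY=\Bun_{\cQ}
$$
is smooth after shrinking $E$. Let $K_{\cY}$ be the pull-back of $K_{y,\chi}$. Now $\hat\Sigma$ is the variety of pairs $(x,\theta)$ with $\theta\in\H^0(X,\mathfrak{q}_{\cF_x}^*\otimes\Omega(\gn))$ restricting to $T$ on $V$.

\begin{Lm}
\label{Lm_small}
For these data $\dim\hat\Sigma\le2\nu_0+O(1)$.
\end{Lm}
\begin{proof}
Let $M'\subset M_x$ be the $\omega$-orthogonal complement of $L_1$. It is an extension
$$
0\to L\to M'\to L_2^{-1}\to0.
$$
Under the identification $\mathfrak{sp}(M_x)=\Sym^2M_x$, the subbundle $\mathfrak{q}_{\cF_x}$ contains $\Sym^2M'$. So $\theta$ gives an $\cN$-valued quadratic form on $M'$ that extends $T$.

Apply Sect.~4.1 with $Q=L_2^{-1}$. The invariant $\xi$ is a section of $L_1^{-2}\otimes\cN^3$, which has degree $\nu_0+O(1)$. By Lemma~\ref{Lm_polar}, the class of $M'$ in $\H^1(X,L\otimes L_2)$ lies in a set of dimension $\le\nu_0+O(1)$.

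This class is the image of $x$ under the surjection $\Sym^2L\to L\otimes L_2$, whose kernel is $L_1^2$. So the kernel of $V\to\H^1(X,L\otimes L_2)$ has dimension at most $\dim\H^1(X,L_1^2)+O(1)=\nu_0+O(1)$. Hence $x$ lies in a set of dimension $\le2\nu_0+O(1)$.

For a fixed $x$, two choices of $\theta$ differ by a section of $(\mathfrak{q}_{\cF_x}/\Sym^2L)^*\otimes\Omega(\gn)$. The bundle $(\mathfrak{q}_{\cF_x}/\Sym^2L)^*$ has a filtration with quotients $L_2\otimes L_1^{-1}$, $\cO$, $\cO$ and $L_2^2$. All of them have degree $\le0$, so the space of such sections has dimension $O(1)$.
\end{proof}

Since $\nu_0<2\gamma/5$, Lemma~\ref{Lm_small} gives (\ref{eq_split}). This completes the proof of Theorem~\ref{Th_1}. \qed

\begin{Rem}
\label{Rem_limits}
i) In the non-split case the loss against $3/4$ comes only from moving families of lines with $r_p>0$. We do not know whether such families exist with $\gamma-\rho$ proportional to $d$.

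\smallskip\noindent
ii) In the split case there is a second obstacle, since rigid lines may be defined over $F$. Still, the exponent is better when $T$ has no small or nearly square value. If $\delta\ge0$ and $\rho(v)-r_p(v)\ge d/2-\delta$ for all lines $v$, then (\ref{eq_main}) holds with $\eta d=3d/4-\delta/2$. For $\nu_0\ge4\deg\gn$ this follows from (\ref{eq_nil}) and Proposition~\ref{Pp_dimension} i). Otherwise $\delta\ge d/2-O(1)$, and part 3) of Theorem~\ref{Th_1} is stronger.
\end{Rem}

\end{document}
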